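\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\let\eps=\varepsilon
\let\vphi=\varphi
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cY{\mathcal Y}

\begin{document}
\title[Sharp thresholds without symmetry]{Sharp thresholds for Ramsey properties without symmetry: primes, homothetic copies, and polynomial progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\ge3$ and $r\ge2$ consider the sets of primes in which every $r$-colouring contains a monochromatic arithmetic progression of length~$k$. We show that this property has a sharp threshold in random subsets of the primes up to~$n$. This follows from a criterion for hypergraphs which, unlike the earlier ones, needs no transitive group of symmetries. The criterion also covers Gallai's theorem and the polynomial van der Waerden theorem. There the threshold is sharp unless it is caused by a subset of bounded size. We exclude this alternative when the pattern or the number of colours is large, and we show that it does occur for some polynomials.

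The proof combines Bourgain's criterion for coarse thresholds with hypergraph containers, following Friedgut, H\`an, Person, and Schacht, and Schacht and Schulenburg. The new ingredient turns a single booster into a family of constraints that is spread over the whole ground set.
\end{abstract}
\maketitle

\section{Introduction}

Many theorems of Ramsey theory stay true when their ground set is replaced by a very sparse random subset. For van der Waerden's theorem this was shown by R\"odl and Ruci\'nski~\cite{RR95,RR97}. The transference principles of Conlon and Gowers~\cite{CG} and of Schacht~\cite{Sch} extended the phenomenon to many other configurations, including multidimensional and polynomial ones.

Such results can be phrased in terms of a sequence $\cH=\cH_n$ of $k$-uniform hypergraphs, whose edges are the copies of the configuration in the ground set $V=V(\cH_n)$. Fix $r\ge2$. An $r$-colouring of a set $X\subseteq V$ is \emph{proper} if it has no monochromatic edge, and $X$ is \emph{colourable} if it has a proper $r$-colouring. Let $V_p$ contain each element of $V$ independently with probability~$p$, and let $\mu(p)$ be the probability that $V_p$ is not colourable. If $V$ is not colourable, then the \emph{threshold} $\hat p=\hat p(n)$ is defined by $\mu(\hat p)=1/2$. It is \emph{sharp} if
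\[
\mu\big((1-\eps)\hat p\big)\to0\qquad\text{and}\qquad\mu\big((1+\eps)\hat p\big)\to1
\]
for every fixed $\eps\in(0,1)$, and \emph{coarse} otherwise.

There is one obvious cause of coarseness. Let $\mu_K(p)$ be the probability that $V_p$ has a non-colourable subset with at most $K$ elements. Passing to a random subset of $V_p$ shows that
\begin{equation}\label{eq:sub}
\mu_K(p')\ge(p'/p)^K\mu_K(p)\qquad\text{for }p'\le p\,.
\end{equation}
We call the threshold \emph{local} if $\mu_K(\hat p)\not\to0$ for some constant~$K$. By~\eqref{eq:sub}, local thresholds are coarse.

Conlon and Gowers~\cite{CG} asked whether the thresholds obtained by transference are sharp. For Ramsey properties the known answers rest on the work of Friedgut and Bourgain~\cite{Fr99}, by which a coarse threshold requires a \emph{booster}, that is, a set of bounded size whose addition raises the probability of the property noticeably. Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT} used this to settle the case of triangles and two colours. Friedgut, H\`an, Person, and Schacht~\cite{FHPS} brought in the container method and treated van der Waerden's theorem in $\ZZ/n\ZZ$ for two colours. Schacht and Schulenburg~\cite{SS} developed this approach for strictly balanced nearly bipartite graphs. The most general result is due to Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS}. It allows any number of colours and applies to a wide class of vertex-transitive hypergraphs.

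Symmetry enters these proofs at the start. The images of one booster under the automorphism group supply the edges of the auxiliary hypergraph to which containers are applied. As both~\cite{FHPS} and~\cite{FKSS} point out, this is why their arithmetic results are confined to cyclic groups. In a set such as the primes there is no such group, and conceivably a few special elements are boosters while all others are not.

We remove the need for symmetry. Our first result concerns the colouring version of the Green--Tao theorem~\cite{GT}, for which the order of magnitude of the threshold was found by Freschi, Hancock, and Treglown~\cite{FHT}.

\begin{theorem}\label{thm:primes}
Let $k\ge3$ and $r\ge2$, and let $V$ be the set of primes up to~$n$. There are constants $c_1>c_0>0$ and a function $c(n)\in[c_0,c_1]$ such that, for every $\eps>0$, the probability that every $r$-colouring of $V_p$ contains a monochromatic arithmetic progression of length~$k$ tends to
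\[
\begin{cases}
0,&\text{if }p\le(1-\eps)c(n)n^{-1/(k-1)}\log n,\\
1,&\text{if }p\ge(1+\eps)c(n)n^{-1/(k-1)}\log n.
\end{cases}
\]
\end{theorem}

The next two results concern Gallai's theorem and the polynomial van der Waerden theorem of Bergelson and Leibman~\cite{BL}.

\begin{theorem}\label{thm:gallai}
Let $d\ge2$ and let $S\subseteq\ZZ^d$ be a set of $k$ points whose affine hull is~$\RR^d$. Let $\cH_n$ be the hypergraph on $[n]^d$ whose edges are the sets $x+hS$ with integers $h\ge1$. For every $r\ge2$ the threshold is sharp if and only if it is not local. If $r^{k-1}\ge3k^4$, then it is sharp and $\hat p=\Theta(n^{-1/(k-1)})$.
\end{theorem}

The last condition holds for all $r\ge2$ when $k\ge20$, and for all $k$ when $r\ge16$.

\begin{theorem}\label{thm:poly}
Let $k\ge3$, let $P_1,\dots,P_k\in\ZZ[X]$ be distinct polynomials vanishing at~$0$, and let $s=\max_{i\ne j}\deg(P_i-P_j)\ge2$. Let $\cH_n$ be the hypergraph on $[n]$ whose edges are the $k$-element sets $\{x+P_1(h),\dots,x+P_k(h)\}$ with integers $h\ge1$. For every $r\ge2$ the threshold is sharp if and only if it is not local. If $r^{k-1}\ge3k^2(s+1)^3$, then it is sharp and $\hat p=\Theta(n^{-1/(s(k-1))})$.
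\end{theorem}

Some condition is needed in the last assertion, as we show in Section~\ref{sec:example}. To our knowledge, sharpness was not known in any instance of these three theorems.

All three follow from one criterion. Let $\Delta_j$ be the largest number of edges of $\cH$ containing $j$ given vertices. A \emph{walk} of length $t$ is a sequence $(x_0,e_1,x_1,\dots,e_t,x_t)$ in which $x_{j-1}$ and $x_j$ are distinct vertices of the edge~$e_j$. A \emph{steering rule} prescribes each $x_j\in e_j\setminus\{x_{j-1}\}$ as a function of $(x_0,e_1,\dots,x_{j-1},e_j)$.

\begin{definition}\label{def:adm}
Let $k\ge3$, $N=|V|\to\infty$, and $q=q(n)\in(0,1)$. The sequence $\cH_n$ is \emph{$q$-admissible} if there are constants $A,\delta>0$ and $t\ge1$ such that the following hold.
\begin{enumerate}[label=\upshape(A\arabic*)]
\item\label{A1} We have $\Delta_1\le Aq^{1-k}$, and $\Delta_j\le AN^{-\delta}q^{j-k}$ for $2\le j\le k-1$.
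\item\label{A2} For every $\beta>0$ there is $\gamma>0$ such that, for large $n$, every set of at least $\beta N$ vertices spans at least $\gamma Nq^{1-k}$ edges.
\item\label{A3} There is a steering rule such that, for all $x,y\in V$, at most $Aq^{(1-k)t}/N$ walks of length $t$ from $x$ to $y$ follow the rule.
\end{enumerate}
\end{definition}

Conditions \ref{A1} and \ref{A2} are the usual hypotheses of a transference theorem, with a polynomial saving in the codegrees. Condition~\ref{A3} takes the place of symmetry. It says that a walker who is handed random edges, and may choose the exit from each, can spread over $V$ in a bounded number of steps.

\begin{theorem}\label{thm:main}
Let $\cH_n$ be $q$-admissible and $r\ge2$. Then $\hat p=O(q)$, and the threshold is sharp if and only if it is not local.
\end{theorem}

The proof follows the plan of~\cite{FHPS,SS}. A booster constrains every colouring, containers compress these constraints into few \emph{cores}, and a second round of randomness defeats all cores at once. As in~\cite{FKSS}, we apply containers to pairs consisting of a vertex and a colour. Section~\ref{sec:tools} collects the tools and states the two main lemmas, Lemmas~\ref{lem:spread} and~\ref{lem:cores}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}, and the lemmas are proved in Sections~\ref{sec:spread} and~\ref{sec:cores}. Theorems~\ref{thm:primes}--\ref{thm:poly} are proved in Section~\ref{sec:appl}, and Section~\ref{sec:remarks} lists what remains open.

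\section{Main tools and outline of the proof}\label{sec:tools}

Until the end of Section~\ref{sec:cores} we fix $r\ge2$ and a $q$-admissible sequence, and we put $m=qN$. Since $\Delta_{k-1}\ge1$, condition~\ref{A1} gives $q=O(N^{-\delta})$. Comparing \ref{A2} with $e(\cH)\le N^2\Delta_2$ gives $m=\Omega(N^\delta)$. Implicit constants may depend on all fixed parameters, but not on $n$ or on the particular sets and weights considered. We write a.a.s.\ for ``with probability tending to~$1$''.

\subsection{Bourgain's criterion for coarse thresholds}
We use Bourgain's theorem from the appendix of~\cite{Fr99} in the following form (see~\cite{Fr05} and~\cite[Section~2]{FHPS}). It makes no symmetry assumption.

\begin{theorem}[Bourgain]\label{thm:bourgain}
For all $C,\tau>0$ there are $K,\xi,\eta>0$ with the following property. Let $\cA$ be an increasing family of subsets of $V$ and let $p=o(1)$. Suppose that $\tau<\PP(V_p\in\cA)<1-\tau$ and $p\frac{d}{dp}\PP(V_p\in\cA)\le C$. Then, for large $n$, with probability at least $\eta$ the set $V_p$ has a subset belonging to the family
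\[
\big\{B\subseteq V\colon |B|\le K\text{ and }\PP(V_p\cup B\in\cA)>\PP(V_p\in\cA)+\xi\big\}\,.
\]
\end{theorem}

\begin{cor}\label{cor:boost}
Suppose that the threshold is coarse but not local. Then there are $K,\eps,\alpha>0$ and, for infinitely many $n$, a probability $p=\Theta(q)$ and a colourable set $B$ with $|B|\le K$ such that
\begin{equation}\label{eq:boost}
\PP\big(V_p\in\cR\text{ and }V_p\cup B\text{ is not colourable}\big)\ge\alpha\,,
\end{equation}
where $\cR$ is the family of all $Z\subseteq V$ with $\PP(Z\cup V_{\eps p}\text{ is colourable})\ge\alpha$.
\end{cor}

\begin{proof}
By coarseness there are constants $\tau>0$ and $\rho>1$ and, for infinitely many~$n$, an interval $[p_1,\rho p_1]$ containing $\hat p$ on which $\tau<\mu<1-\tau$. Put $C=2/\log\rho$ and let $p$ maximise $\mu(x)-C\log x$ on this interval. Then $C\log(p/p_1)\le1$, so $p\le\sqrt\rho\,p_1$. Maximality gives
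\[
p\mu'(p)\le C\qquad\text{and}\qquad\mu\big((1+\eps)p\big)\le\mu(p)+C\eps\quad\text{for }0<\eps\le\sqrt\rho-1\,.
\]
By Fact~\ref{fact:one} below, $p=O(q)=o(1)$. Apply Theorem~\ref{thm:bourgain} to the family of non-colourable sets. As the threshold is not local, \eqref{eq:sub} gives $\mu_K(p)\to0$. So one of the sets $B$ provided by the theorem is colourable.

Fix $\eps\le\min\{\sqrt\rho-1,\xi/(2C)\}$ and put $\alpha=\xi/4$. Let $Z=V_p$ and $V_{\eps p}$ be independent. Their union is non-colourable with probability at most $\mu(p)+\xi/2$. Hence, with probability at least $2\alpha$, the set $Z\cup V_{\eps p}$ is colourable and $Z\cup B$ is not. The sets $Z\notin\cR$ contribute at most $\alpha$ to this, which proves~\eqref{eq:boost}.

If $Z$ and $B$ are colourable and $Z\cup B$ is not, then some edge in $Z\cup B$ has between $1$ and $k-1$ vertices in~$B$. The expected number of such edges is $O(\sum_{j<k}\Delta_jp^{k-j})=O(p/q)$. Therefore $p=\Omega(q)$.
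\end{proof}

\subsection{Hypergraph containers}
The container theorem is due to Balogh, Morris, and Samotij~\cite{BMS} and to Saxton and Thomason~\cite{ST}. We need the weighted version of Nenadov and Pham~\cite[Theorem~1.1]{NP}.

\begin{theorem}\label{thm:cont}
For all $\ell,C,\eta>0$ there is $T$ such that the following holds. Let $\tau\in(0,1]$, and let $\nu$ be a probability measure on the non-empty subsets $E$ of a finite set $\Omega$ with $|E|\le\ell$. Suppose that
\[
\nu(\{E\colon X\subseteq E\})\le C\tau^{|X|-1}/|\Omega|\qquad\text{for all non-empty }X\subseteq\Omega\,.
\]
Then every $I\subseteq\Omega$ which contains no member of the support of $\nu$ has a subset $F$ with $|F|\le T\tau|\Omega|$ and $I\subseteq F\cup J(F)$, where $J(F)$ depends only on $F$ and satisfies $\nu(\{E\colon E\subseteq J(F)\})<\eta$.
\end{theorem}

The following consequence is standard (cf.~\cite{BMS,ST}).

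\begin{fact}\label{fact:one}
There is a constant $C_1$ with $\mu(C_1q)\to1$. In particular, $\hat p=O(q)$.
\end{fact}

\begin{proof}
Apply Theorem~\ref{thm:cont} with $\tau=q$ to the uniform measure on the edges of~$\cH$. By \ref{A1} and \ref{A2} its hypothesis holds, and we can choose $\eta$ so that $|J(F)|\le N/(4r)$ for all~$F$. Let $p=C_1q$ with $C_1$ large. A.a.s.\ $|V_p|\ge3pN/4$. If in addition $V_p$ is colourable, then its largest colour class yields a set $F\subseteq V_p$ with $|F|\le Tm$ and $|V_p\cap J(F)\setminus F|\ge pN/(2r)$. By Chernoff's inequality, such a set exists with probability at most
\[
\sum_{i\le Tm}\binom Nip^i\,e^{-pN/(12r)}\le(Tm+1)(eC_1/T)^{Tm}e^{-C_1m/(12r)}=o(1)\,.\qedhere
\]
\end{proof}

\subsection{Main probabilistic lemmas}
An \emph{arm} of a set $X\subseteq V$ is a $(k-1)$-set $R\subseteq V\setminus X$ such that $R\cup\{x\}$ is an edge for some $x\in X$. We say that $X$ is \emph{clean} in $Z$ if
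\begin{itemize}
\item no edge $e$ with $e\setminus X\subseteq Z$ satisfies $2\le|e\cap X|\le k-1$, and
\item the arms of $X$ contained in $Z$ are pairwise disjoint.
\end{itemize}
This depends only on $Z\setminus X$.

\begin{fact}\label{fact:clean}
If $|X|=O(1)$ and $p=O(q)$, then $X$ is clean in $V_p$ with probability $1-O(N^{-\delta})$.
\end{fact}

\begin{proof}
For $2\le j\le k-1$, the expected number of edges $e$ with $|e\cap X|=j$ and $e\setminus X\subseteq V_p$ is $O(\Delta_jq^{k-j})$. For $1\le j\le k-2$, the expected number of pairs of arms in $V_p$ sharing exactly $j$ vertices is $O(\Delta_1\Delta_{j+1}q^{2k-2-j})$. Both quantities are $O(N^{-\delta})$ by~\ref{A1}.
\end{proof}

Let $\psi$ be an $r$-colouring of some subset of~$V$. Colour $i$ is \emph{blocked} at $y\in V$ if there is an edge $e\ni y$ such that $\psi$ gives colour $i$ to all of $e\setminus\{y\}$. We say that $\psi$ \emph{pins}~$y$ if at least $r-1$ colours are blocked at~$y$.

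A set $Y$ is \emph{$u$-regular} for $Z$ if $Y\cap Z=\emptyset$ and the arms of $Y$ contained in $Z$ are pairwise disjoint and at most $u$ in number. It is \emph{$u$-critical} for a pair $(Z_1,Z_2)$ if it is $u$-regular for $Z_2$ and, for every proper colouring $\vphi$ of $Z_1\cup Z_2$, the restriction $\vphi|_{Z_2}$ pins a vertex of~$Y$.

Finally, a \emph{$(u,C)$-spread weight} is a non-negative function $w$ on the non-empty subsets of $V$ of size at most $u$ such that
\[
\sum_{Y\ni v}w(Y)\le C/N\qquad\text{for all }v\in V\,.
\]
Its total mass is at most $C$. The first lemma replaces the orbit of the booster.

\begin{lemma}\label{lem:spread}
For all $C_0,K,\alpha>0$ there are $u,C,\alpha'>0$ such that the following holds for large~$n$. Let $p\le C_0q$ and $p'=1-\sqrt{1-p}$. Let $B$ be a colourable set with $|B|\le K$, and let $\cR$ be a family of colourable sets which is closed under taking subsets and satisfies~\eqref{eq:boost}. Then there are a set $Z_1\subseteq V$ and a $(u,C)$-spread weight $w$ such that, with probability at least $\alpha'$, the set $Z_2=V_{p'}$ satisfies
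\begin{enumerate}[label=\upshape(S\arabic*)]
\item\label{S1} $Z_1\cup Z_2\in\cR$, and
\item\label{S2} the $u$-critical sets for $(Z_1,Z_2)$ have total weight at least $\alpha'$.
\end{enumerate}
\end{lemma}

The second lemma produces the cores.

\begin{lemma}\label{lem:cores}
For all $C_0,u,C,\alpha'>0$ there is $\beta>0$ such that the following holds for large~$n$. Let $p\le C_0q$ and let $w$ be a $(u,C)$-spread weight. With probability at least $1-\alpha'/2$, the set $Z=V_p$ has the following property. For every family $\cY$ of $u$-regular sets for $Z$ with $w(\cY)\ge\alpha'$ there is a family $\cC$ of colourings of subsets of $Z$ such that
\begin{enumerate}[label=\upshape(C\arabic*)]
\item\label{C1} $|\cC|\le\exp(o(m))$,
\item\label{C2} every $\psi\in\cC$ pins at least $\beta N$ vertices, and
\item\label{C3} every colouring of $Z$ which pins a vertex of each $Y\in\cY$ extends some $\psi\in\cC$.
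\end{enumerate}
\end{lemma}

\subsection{Cores and the second round}
A colouring that pins many vertices is unlikely to survive further random vertices.

\begin{fact}\label{fact:janson}
Let $\beta>0$ be fixed and $p=\Theta(q)$. If a colouring $\psi$ of $X\subseteq V$ pins at least $\beta N$ vertices, then $\psi$ extends to a proper colouring of $X\cup V_p$ with probability at most $\exp(-\Omega(m))$.
\end{fact}

\begin{proof}
There are a colour $i$ and a set $U$ of at least $\beta N/r$ vertices at which all colours other than $i$ are blocked. A proper extension gives colour $i$ to all of $U\cap V_p$, so this set spans no edge. By~\ref{A2}, its expected number of edges is $\Omega(Nq^{1-k}q^k)=\Omega(m)$. By~\ref{A1} and $\Delta_k=1$,
\[
\sum_{e\cap e'\ne\emptyset}p^{|e\cup e'|}=O\Big(N\Delta_1\sum_{j=1}^k\Delta_jq^{2k-j}\Big)=O(m)\,.
\]
The claim follows from Janson's inequality~\cite[Theorem~2.14]{JLR}.
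\end{proof}

\section{Proof of the main theorem}\label{sec:main}

A coarse threshold that is not local provides one colourable booster $B$, which may sit in a very special position. For a given set $Z$ it imposes a single constraint on the colourings of $Z$, far too little for the container method. We obtain many constraints by varying the part of $Z$ that lies close to~$B$.

To extend a colouring to $B$, it suffices to recolour one vertex in each arm of~$B$. This in turn requires recolouring one vertex in each arm of those vertices, and so on. We choose these vertices by the steering rule and stop at a large constant depth. If $Z\cup B$ is not colourable, then every proper colouring of the remaining vertices must pin a vertex on the last level.

We then delete the chosen vertices from $Z$ and consider all ways of putting such a tree of vertices back. The other vertices of the arms are kept in $Z$, so they never have to be coloured anew. The last levels of these trees are spread over $V$, and a positive proportion of them are critical. This is Lemma~\ref{lem:spread}. After that, cores and a union bound finish the proof as in~\cite{FHPS,SS}.

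\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\hat p=O(q)$ by Fact~\ref{fact:one}, and local thresholds are coarse. Suppose that the threshold is coarse but not local. Let $K,\eps,\alpha,p,B$, and $\cR$ be given by Corollary~\ref{cor:boost}, for a large~$n$. The family $\cR$ consists of colourable sets and is closed under taking subsets. So Lemma~\ref{lem:spread} yields constants $u,C,\alpha'$, a set $Z_1$, and a weight~$w$.

Apply Lemma~\ref{lem:cores} to $w$ with $p'$ in place of~$p$. With probability at least $\alpha'/2$ the set $V_{p'}$ satisfies the conclusions of both lemmas. Fix such a set $Z_2$, and let $\cC$ be the family obtained when $\cY$ consists of the $u$-critical sets for $(Z_1,Z_2)$.

Every proper colouring of $Z_1\cup Z_2\cup V_{\eps p}$ restricts to a proper colouring of $Z_1\cup Z_2$. By criticality and~\ref{C3}, it therefore extends some $\psi\in\cC$. Now \ref{S1}, \ref{C1}, \ref{C2}, and Fact~\ref{fact:janson} give
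\[
\alpha\le\PP(Z_1\cup Z_2\cup V_{\eps p}\text{ is colourable})\le\exp(o(m))\exp(-\Omega(m))=o(1)\,,
\]
a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:spread}}\label{sec:spread}

Fix $p$, $B$, and $\cR$ as in the lemma, and put $L=t\lceil1/\delta\rceil$. A walk of length at most $L$ is \emph{steered} if it follows the rule from~\ref{A3}, restarted after every $t$ steps.

\subsection{Steered trees}
A \emph{shape} is a rooted forest of depth at most $L$ whose roots are the elements of $B$ and whose other nodes are $1,\dots,g$, where the parent $\pi(i)$ of $i$ is a root or a smaller node. A \emph{tree} $T$ of shape $\pi$ consists of edges $e_1,\dots,e_g$ and vertices $y_1,\dots,y_g$ such that, with $y_b=b$ for $b\in B$,
\begin{itemize}
\item $y_{\pi(i)}\in e_i$, and the sets $S_i=e_i\setminus\{y_{\pi(i)}\}$ are disjoint from each other and from~$B$;
\item the edges and vertices along the path from a root to any node $i$ form a steered walk ending in $y_i\in S_i$.
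\end{itemize}
The vertices $y_1,\dots,y_g$ are the \emph{pivots}, and those of depth $L$ are the \emph{tips}. We write $D(T)$ for the set of pivots and $Y(T)$ for the set of tips, and we put
\[
X(T)=\bigcup_i\big(S_i\setminus\{y_i\}\big)\qquad\text{and}\qquad U(T)=B\cup\bigcup_iS_i\,.
\]

Every set $Z$ determines a tree by the following exploration. Start with the tree without edges. Suppose that some $y$, which is an element of $B$ or a pivot of depth less than $L$, lies in an edge $e$ with $e\setminus\{y\}\subseteq Z\setminus U(T)$. Then add $e$, together with the pivot prescribed by the steering rule. Break ties by a fixed ordering, and stop when there is no such edge.

\begin{lemma}\label{lem:explore}
There is a constant $u$ such that, with probability at least $1-\alpha/2$, the tree $T$ determined by $Z=V_p$ has the following properties.
\begin{enumerate}[label=\upshape(E\arabic*)]
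\item\label{E1} It has at most $u$ edges, and $Y(T)$ is $u$-regular for $Z\setminus U(T)$.
\item\label{E2} Every edge in $Z\cup B$ that meets $B\cup D(T)$ is contained in $B$, or contains some~$S_i$, or consists of a tip and $k-1$ vertices of $Z\setminus U(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each edge of $T$ is the last edge of a steered walk from $B$ whose edges add pairwise disjoint $(k-1)$-subsets of~$Z$. Each arm of $Y(T)$ in $Z\setminus U(T)$ extends such a walk by one further edge of this kind. So the expected total number of these edges and arms is at most $K\sum_{j\le L+1}(\Delta_1p^{k-1})^j=O(1)$. Choose $u$ so that this number exceeds $u$ with probability at most $\alpha/4$.

Consider the sequences $B=U_0\subseteq\dots\subseteq U_g$ with $g\le u$ in which each $U_i\setminus U_{i-1}$ is an arm of $U_{i-1}$. The expected number of them with $U_g\setminus B\subseteq Z$ is $O(1)$. Whether $U_g$ is clean is independent of this event. Hence, by Fact~\ref{fact:clean}, a.a.s.\ all these sets $U_g$ are clean in~$Z$. We may thus assume that $U_i=B\cup S_1\cup\dots\cup S_i$ is clean at every stage of the exploration. This gives~\ref{E1}.

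Let $e$ be an edge as in~\ref{E2} with $e\not\subseteq B$. If $e\subseteq U(T)$, take the least $i$ with $e\subseteq U_i$. Since $|S_i|<k$, the edge $e$ meets $U_{i-1}$, and by cleanness it does so in exactly one vertex. Hence $S_i\subseteq e$. If $e\not\subseteq U(T)$, then $e$ has exactly one vertex in $U(T)$. This vertex lies in $B\cup D(T)$, and it is a tip because the exploration has stopped.
\end{proof}

\begin{fact}\label{fact:extend}
Assume \ref{E2}, and let $\vphi$ be a proper colouring of $Z\setminus(B\cup D(T))$ whose restriction to $Z\setminus U(T)$ pins no tip. Then $Z\cup B$ is colourable.
\end{fact}

\begin{proof}
Colour $B$ properly. As $k\ge3$, every $S_i$ contains a vertex $x_i\ne y_i$, and $x_i$ is coloured by~$\vphi$. Give $y_i$ a colour different from $\vphi(x_i)$. If $y_i$ is a tip, we can and do choose a colour that is not blocked by the restriction of $\vphi$ to $Z\setminus U(T)$. No $S_i$ is monochromatic, so by~\ref{E2} the resulting colouring is proper.
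\end{proof}

\subsection{The distribution of the tips}
Fix a shape $\pi$ with $g\le u$ non-root nodes. For $Z_1\subseteq V$ and non-empty $Y\subseteq V$ define
\[
w_{Z_1}(Y)=q^g\,\big|\{T\text{ of shape }\pi\colon Y(T)=Y\text{ and }X(T)\subseteq Z_1\}\big|\,,
\]
and let $d_{Z_1}(v)=\sum_{Y\ni v}w_{Z_1}(Y)$.

\begin{lemma}\label{lem:tips}
For $Z_1=V_{p'}$ we have $\EE\sum_{v\in V}d_{Z_1}(v)^2=O(1/N)$.
\end{lemma}

\begin{proof}
The expectation equals
\[
\sum_Tq^g(p')^{|X(T)|}\sum_{v\in Y(T)}\ \sum_{T'\colon v\in Y(T')}q^g(p')^{|X(T')\setminus X(T)|}\,.
\]
There are at most $\Delta_1^g$ trees $T$, and $|X(T)|=(k-2)g$. So it suffices to show that the innermost sum is $O(1/N)$ for fixed $v$ and $X=X(T)$.

Call a walk $(x,e,y)$ of length one a \emph{step}. Give it the weight $q^{k-1-j}$, where $j=|X\cap e\setminus\{x,y\}|$, and call it \emph{old} if $j\ge1$. Up to a constant factor, the summand of $T'$ is at most the product of the weights of its $g$ steps. By~\ref{A1}, the old steps that start at a given vertex have total weight
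\[
O\Big(\sum_{j=1}^{k-2}\Delta_{j+1}q^{k-1-j}\Big)=O(N^{-\delta})\,,
\]
and all steps that start there have total weight $O(1)$. The same bounds hold for the steps that end at a given vertex.

Fix the node of $T'$ which carries $v$. Sum over the edges at all nodes off the path leading to it, in decreasing order of the nodes. This costs a factor $O(1)$. It remains to bound the total weight of the steered walks of length $L$ from a given $b\in B$ to~$v$. Cut such a walk into $\lceil1/\delta\rceil$ blocks of $t$ steps.

The walks with an old step in every block have total weight $O(N^{-\delta\lceil1/\delta\rceil})=O(1/N)$. For the others, fix a block without old steps. The part before this block is summed forwards from $b$, and the part after it backwards from $v$, each at a cost of $O(1)$. Now both ends of the block are fixed, and by~\ref{A3} the choices for the block have total weight at most $q^{(k-1)t}\cdot Aq^{(1-k)t}/N=A/N$.
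\end{proof}

\subsection{Proof of Lemma~\ref{lem:spread}}
Let $Z_1$ and $Z_2$ be independent copies of $V_{p'}$. Then $Z=Z_1\cup Z_2$ is distributed as $V_p$. Let $T$ be the tree determined by~$Z$. By~\eqref{eq:boost} and Lemma~\ref{lem:explore}, with probability at least $\alpha/2$ we have
\begin{enumerate}[label=(\roman*)]
\item\label{i} $Z\in\cR$, the set $Z\cup B$ is not colourable, and \ref{E1} and \ref{E2} hold.
\end{enumerate}
Given $Z$, its elements are assigned to $Z_1$ and $Z_2$ independently. Each lies only in $Z_1$ with probability at least $1/3$, and likewise for~$Z_2$. There are boundedly many shapes with at most $u$ non-root nodes. Hence there is a shape $\pi$, with $g$ such nodes say, for which with probability $\Omega(1)$ we have \ref{i} together with
\begin{enumerate}[label=(\roman*),start=2]
\item\label{ii} $T$ has shape $\pi$, the set $U(T)\setminus B$ lies in $Z_1\setminus Z_2$, and all arms of $Y(T)$ in $Z\setminus U(T)$ lie in~$Z_2$.
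\end{enumerate}

Consider an outcome satisfying \ref{i} and \ref{ii}, and put $Z_1'=Z_1\setminus D(T)$. Then $X(T)\subseteq Z_1'$, and $Z_1'\cup Z_2=Z\setminus D(T)$ belongs to~$\cR$. An edge consisting of a tip and $k-1$ vertices of $Z_2$ contains no $S_i$, since $|S_i|\ge2$ and $S_i\cap Z_2=\emptyset$. So \ref{E2} and \ref{ii} show that $Y(T)$ has the same arms in $Z_2$ as in $Z\setminus U(T)$. By \ref{E1} and Fact~\ref{fact:extend}, the set $Y(T)$ is therefore $u$-critical for $(Z_1',Z_2)$. In particular it is non-empty, as $Z_1'\cup Z_2$ is colourable.

The outcome $(Z_1,Z_2)$ can be recovered from $(Z_1',Z_2,T)$. Its probability is that of the outcome $(Z_1',Z_2)$ multiplied by $(p'/(1-p'))^g=O(q^g)$. Summing over all outcomes, and renaming $Z_1'$ as $Z_1$, we obtain a constant $\alpha_1>0$ with
\begin{equation}\label{eq:switch}
\EE\Big[\mathbf 1_{\{Z_1\cup Z_2\in\cR\}}\sum_{Y\ u\text{-critical for }(Z_1,Z_2)}w_{Z_1}(Y)\Big]\ge\alpha_1\,.
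\end{equation}

Now change $w_{Z_1}(Y)$ to zero whenever $Y$ contains a vertex $v$ with $d_{Z_1}(v)>C/N$. The new weight is $(u,C)$-spread and depends only on~$Z_1$. The mass removed is at most $(N/C)\sum_vd_{Z_1}(v)^2$. By Lemma~\ref{lem:tips}, its expectation is at most $\alpha_1/2$ if the constant $C\ge1$ is large enough. So we can fix $Z_1$ such that, with the new weight~$w$, the random variable in~\eqref{eq:switch} has expectation at least $\alpha_1/2$ over~$Z_2$. This variable is at most~$C$. Hence it is at least $\alpha_1/4$ with probability at least $\alpha_1/(4C)$, and the lemma holds with $\alpha'=\alpha_1/(4C)$.\qed

\section{Proof of Lemma~\ref{lem:cores}}\label{sec:cores}

In this section ``regular'' means $u$-regular for $Z=V_p$. For a regular set $Y$, let $M(Y)$ be the union of its arms in~$Z$. Then $|M(Y)|\le\ell$, where $\ell=(k-1)u$. For $X\subseteq Z$, let $d(X)$ be the total weight of the regular sets $Y$ with $X\subseteq M(Y)$.

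\subsection{Degrees and codegrees}
For $j=1,2$ put
\[
Q_j=\sum_{X\subseteq Z,\,|X|=j}d(X)^2=\sum_{Y,Y'\text{ regular}}w(Y)w(Y')\binom{|M(Y)\cap M(Y')|}{j}\,.
\]

\begin{lemma}\label{lem:second}
We have $\EE Q_1=O(1/m)$ and $\EE Q_2=O(N^{-\delta}/m)$.
\end{lemma}

\begin{proof}
Give a pair $(Y,Y')$ the weight $w(Y)w(Y')$. As the binomial coefficients are bounded, it suffices to bound the expected weight of the regular pairs with $|M(Y)\cap M(Y')|\ge j$.

For $1\le i\le k-1$, let $W_i$ be the expected total weight of the quadruples $(Y,Y',R,R')$ in which $R,R'\subseteq Z$ are arms of $Y$ and $Y'$, respectively, with $|R\cap R'|=i$. There are $O(N\Delta_1\Delta_i)$ ways to choose $R$ and $R'$ together with vertices $y$ and $y'$ completing them to edges. The pairs with $y\in Y$ and $y'\in Y'$ have weight at most $C^2/N^2$. Thus
\[
W_i=O\big(N^{-1}\Delta_1\Delta_iq^{2k-2-i}\big)=O\big(\Delta_iq^{k-i}/m\big)\,.
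\]
By~\ref{A1} this is $O(1/m)$ for $i=1$ and $O(N^{-\delta}/m)$ for $i\ge2$. The bound on $\EE Q_1$ follows.

For $Q_2$ we may now ignore the pairs for which an arm of $Y$ in $Z$ and an arm of $Y'$ in $Z$ share two vertices. Consider any other regular pair with two distinct vertices $z,\tilde z\in M(Y)\cap M(Y')$. There are arms $R,\tilde R\subseteq Z$ of $Y$ and arms $R',\tilde R'\subseteq Z$ of $Y'$ with
\[
R\cap R'=\{z\}\qquad\text{and}\qquad\tilde R\cap\tilde R'=\{\tilde z\}\,.
\]
We claim that $X=Y\cup Y'\cup R\cup R'$ is not clean in~$Z$.

By symmetry we may assume that $\tilde R\ne R$. Then $\tilde R\cap R=\emptyset$ by regularity, and $\tilde R\cap X=\tilde R\cap R'$ has at most one element. If it has one, then the edge formed by $\tilde R$ and a vertex of $Y$ has exactly two vertices in $X$, and the claim holds. Otherwise $\tilde z\notin R'$, so $\tilde R'\ne R'$, and the same argument applies to~$\tilde R'$. In the remaining case both $\tilde R$ and $\tilde R'$ are disjoint from~$X$. They are then distinct arms of $X$ which intersect, and the claim holds again.

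For a fixed quadruple $(Y,Y',R,R')$, the cleanness of $X$ is independent of the event $R\cup R'\subseteq Z$. By Fact~\ref{fact:clean}, the pairs under consideration have expected weight $O(N^{-\delta})W_1=O(N^{-\delta}/m)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cores}}
Put $\theta=N^{-\delta/3}$. By Lemma~\ref{lem:second} and the inequalities of Markov and Chernoff, there is a constant $C_2$ such that, with probability at least $1-\alpha'/2$,
\[
|Z|\le2C_0m\,,\qquad Q_1\le C_2/m\,,\qquad\text{and}\qquad Q_2\le\theta^2/m\,.
\]
Fix such a set $Z$ and a family $\cY$ as in the lemma. If $M(Y)=\emptyset$ for some $Y\in\cY$, then no colouring of $Z$ pins a vertex of $Y$, and we take $\cC=\emptyset$. So assume otherwise.

Delete from $\cY$ all sets $Y$ for which $M(Y)$ contains a vertex $z$ with $d(\{z\})>4C_2/(\alpha'm)$, or a pair $X$ with $d(X)>\theta/m$. The deleted weight is at most
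\[
\frac{\alpha'm}{4C_2}Q_1+\frac m\theta Q_2\le\frac{\alpha'}4+\theta\,.
\]
Hence the remaining family $\cY'$ has weight at least $\alpha'/2$.

Let $\Omega=Z\times[r]$, and regard colourings of subsets of $Z$ as subsets of~$\Omega$. Call a colouring of $M(Y)$ \emph{free} if it pins no vertex of~$Y$. Free colourings exist, because the arms in $Z$ are disjoint and each can be given two colours. Define a probability measure $\nu$ by choosing $Y\in\cY'$ with probability proportional to $w(Y)$, and then a free colouring of $M(Y)$ uniformly at random.

Under $\nu$, a given element of $\Omega$ is covered with probability $O(1/m)$, and two given elements with probability $O(\theta/m)$. Since $|\Omega|=O(m)$, Theorem~\ref{thm:cont} applies with $\tau=\theta^{1/\ell}$ and $\eta=r^{-\ell}/4$.

Let $\vphi$ be a colouring of $Z$ as in~\ref{C3}. It contains no member of the support of $\nu$, so $\vphi\subseteq J$ for one of the sets $J=F\cup J(F)$. As $|F|\le T\tau|\Omega|$ and $\tau\to0$, there are only $\exp(o(m))$ such sets~$J$. Moreover, for large $n$ each of them satisfies
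\begin{equation}\label{eq:few}
\nu(\{E\colon E\subseteq J\})<\eta+O(|F|/m)\le r^{-\ell}/2\,.
\end{equation}
We keep only those $J$ which contain a colouring of all of~$Z$. For each of them, every list $J_z=\{i\colon(z,i)\in J\}$ is non-empty. Define the \emph{core} $\psi_J$ on $\{z\in Z\colon|J_z|=1\}$ by giving $z$ the only colour in~$J_z$, and let $\cC$ be the family of these cores. Every colouring of $Z$ contained in $J$ extends $\psi_J$, so \ref{C1} and \ref{C3} hold.

To prove~\ref{C2}, suppose that $\psi_J$ pins no vertex of some $Y\in\cY'$. Colour the arms of $Y$ in $Z$ from the lists $J_z$, one arm at a time. If an arm contains a vertex $z$ with $|J_z|\ge2$, then we can make it non-monochromatic, since it has at least two vertices. On all other arms our colouring agrees with~$\psi_J$. The result blocks the same colours at the vertices of $Y$ as $\psi_J$ does. Thus it is a free colouring of $M(Y)$ contained in~$J$, and given $Y$ it is chosen with probability at least $r^{-\ell}$.

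By~\eqref{eq:few}, such sets $Y$ carry at most half of the weight of~$\cY'$. So the sets containing a vertex pinned by $\psi_J$ have weight at least $\alpha'/4$. Since $w$ is $(u,C)$-spread, \ref{C2} follows with $\beta=\alpha'/(4C)$.\qed

\section{Proofs of Theorems~\ref{thm:primes}--\ref{thm:poly}}\label{sec:appl}

We have to verify admissibility and, in the stated ranges, to show that $\mu(c_0q)\to0$ for some constant $c_0>0$. The latter gives $\hat p=\Theta(q)$. By~\eqref{eq:sub} it also gives $\mu_K(\hat p)\to0$ for every~$K$, so the threshold is then sharp by Theorem~\ref{thm:main}.

\subsection{Colouring below the threshold}
The arguments in this subsection are modelled on those of R\"odl and Ruci\'nski~\cite{RR97} and of Nenadov and Steger~\cite{NS}.

A \emph{growth sequence} starts with one vertex and adds edges one at a time, each containing at least one old and at least one new vertex. An edge is \emph{loose} if it contains exactly one old vertex, and \emph{tight} otherwise. The \emph{cost} of the sequence is the number of new vertices introduced by tight edges.

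\begin{lemma}\label{lem:cost}
Assume \ref{A1} and $\Delta_2=O(1)$, and let $\kappa\ge0$ be an integer with $Nq^{\kappa+2}\to0$. Then there is $c_0>0$ such that for $p=c_0q$ a.a.s.\ every growth sequence in $V_p$ has cost at most~$\kappa$.
\end{lemma}

\begin{proof}
Stop a sequence as soon as its cost exceeds~$\kappa$. It then has at most $\kappa+1$ tight edges. If it has $j$ loose edges, then its number $v$ of vertices satisfies
\[
(k-1)j+\kappa+2\le v\le k(j+1)+\kappa\,.
\]
We count the possible vertex sets. There are $N$ choices for the first vertex and at most $v^2\Delta_2$ for each tight edge. The loose edges form at most $\kappa+1$ runs. A run of $j'$ edges is a forest hanging from the earlier vertices. Go through this forest in breadth-first order, recording for each vertex how many edges hang from it and which they are. This leaves at most $2^{v+j'}\Delta_1^{j'}$ possibilities. In total there are at most $C^{j+1}N\Delta_1^j$ vertex sets, for some constant~$C$. The expected number of them in $V_p$ is at most
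\[
CNp^{\kappa+2}\sum_{j\ge0}\big(CAc_0^{k-1}\big)^j\,,
\]
which tends to zero if $c_0$ is small.
\end{proof}

\begin{lemma}\label{lem:det}
Let $k\ge3$ and let $\cG$ be a $k$-uniform hypergraph in which every growth sequence has cost at most~$\kappa$.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{da} Suppose that for every set $W$ of at most $k-1+\kappa$ vertices, fewer than $r^{k-1}$ edges have at least $k-1$ vertices in~$W$. Then $\cG$ is $r$-colourable.
\item\label{db} If $\kappa=k-2$, then $\cG$ is $2$-colourable.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=2$ in case~\ref{db}. Suppose that $\cE$ is a minimal non-$r$-colourable subhypergraph of~$\cG$. It is connected, so it has a spanning growth sequence in which a tight edge is used whenever one is available. Let $O$ be the set of vertices present just before the last loose edge, and let $W=V(\cE)\setminus O$. Then $|W|\le k-1+\kappa$, and every edge of $\cE$ that meets $W$ has at most one vertex in~$O$. By minimality, $O$ has a proper colouring in~$\cE$, which we fix. If $W$ is coloured at random, then each edge meeting $W$ is monochromatic with probability $r^{1-k}$. So at least $r^{k-1}$ edges meet $W$, which proves~\ref{da}.

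In case~\ref{db} we have $|W|\le2k-3$. Let $f$ be an edge and $x\in f\cap W$. Take a proper colouring of $\cE-f$ and change the colour of~$x$. This must create a monochromatic edge~$f'$, and $f\cap f'=\{x\}$. Both edges have at least $k-1$ vertices in~$W$. Hence
\[
|W|=2k-3\,,\qquad|f\cap W|=k-1\,,\qquad\text{and}\qquad f'\cap W=(W\setminus f)\cup\{x\}\,.
\]
Applying this twice, we can exchange any vertex of $f\cap W$ for any vertex of $W\setminus f$. So every $(k-1)$-subset of $W$ forms an edge with some vertex of~$O$, which we call an \emph{apex}.

Let $k\ge4$. Start a growth sequence with $f$. Introduce the $k-2$ vertices of $W\setminus f$ one at a time, by edges that share $k-2\ge2$ vertices with $f\cap W$. These edges are tight. An apex other than that of $f$ either appears in one of them or can be added by a further tight edge, and then the cost exceeds $k-2$. So there is only one apex. Give its colour to $k-2$ vertices of $W$, and the other colour to the rest of~$W$. This colours $\cE$ properly, a contradiction.

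Let $k=3$ and $W=\{a,b,c\}$. At least four edges meet $W$, so we may assume that there are edges $abo$, $abo'$, $bcx$, and $cay$ with apexes $o\ne o'$, $x$, and~$y$. The sequence $abo,abo'$ has cost~$1$. If $x$ or $y$ lies in $\{o,o'\}$, then appending $bcx$ or $cay$, respectively, raises the cost to~$2$. Otherwise, if $x\ne y$, appending both edges raises it to~$2$. In the remaining case the sequence $bcx,cax,abo$ has cost~$2$. Each case contradicts $\kappa=1$.
\end{proof}

\subsection{Progressions in the primes}
We need two results from number theory. The first is the counting form of the Green--Tao theorem. It is what their proof gives when the parameter of the $W$-trick is a large constant (see \cite[Theorem~1.2 and Section~11]{GT}).

\begin{theorem}[Green \& Tao]\label{thm:GT}
For all $k\ge3$ and $\beta>0$ there is $\gamma>0$ such that, for large~$n$, every set of at least $\beta n/\log n$ primes up to $n$ contains at least $\gamma n^2/\log^kn$ arithmetic progressions of length~$k$.
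\end{theorem}

The second is the standard upper bound sieve (see, e.g., \cite[Chapter~6]{FI}).

\begin{lemma}\label{lem:sieve}
Let $f$ affine forms in $D$ variables with rational coefficients be given. Suppose that modulo all but at most $b$ primes they are defined, non-constant, and pairwise non-proportional. Then they all take prime values at no more than $O(n^D/\log^fn)$ points of $[n]^D$, where the implicit constant depends only on $D$, $f$, and~$b$.
\end{lemma}

Indeed, modulo each non-exceptional prime $\ell$ the forms vanish on $f$ distinct hyperplanes, whose union has density $f/\ell+O(\ell^{-2})$. One sieves by these primes up to a small power of~$n$.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Let $\cH_n$ be the hypergraph of $k$-term progressions in~$V$, and put $q=n^{-1/(k-1)}\log n$. Then $N\sim n/\log n$, $q^{1-k}=n/\log^{k-1}n$, and $\Delta_2\le k^2$. Condition~\ref{A2} is Theorem~\ref{thm:GT}.

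Suppose that $x$ and $y$ occupy prescribed distinct positions in a progression. Then its other terms are $(1-\rho)x+\rho y$ for $k-2$ distinct rationals $\rho\notin\{0,1\}$, whose numerators and denominators are bounded in terms of~$k$. Fix a prime $x$ and regard $y$ as the variable. Lemma~\ref{lem:sieve} applies to these forms together with~$y$, the exceptional primes being $x$ and the primes below a bound depending on~$k$. This gives $\Delta_1=O(n/\log^{k-1}n)$, and \ref{A1} holds with $\delta=1/k$.

We verify \ref{A3} with $t=4$ and an arbitrary steering rule. Let $a_j(x,y)$ be the number of all walks of length $j$ from $x$ to~$y$. It is symmetric in $x$ and $y$, so by the Cauchy--Schwarz inequality
\[
a_4(x,y)=\sum_za_2(x,z)a_2(z,y)\le\sqrt{a_4(x,x)\,a_4(y,y)}\,.
\]
Consider a closed walk through $x,x_1,x_2,x_3,x$, and prescribe the positions of consecutive vertices in their common edges. The remaining terms of the four progressions, together with $x_1,x_2,x_3$, give $4(k-2)+3=4k-5$ affine forms in $(x_1,x_2,x_3)$. The forms coming from the four edges involve exactly the variables $\{x_1\}$, $\{x_1,x_2\}$, $\{x_2,x_3\}$, and $\{x_3\}$, respectively. Those from the first and last edge have non-zero constant terms. Hence the forms are pairwise non-proportional modulo every prime other than $x$ and the small primes. Lemma~\ref{lem:sieve} gives
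\[
a_4(x,x)=O\big(n^3/\log^{4k-5}n\big)=O\big(q^{4(1-k)}/N\big)\,,
\]
as required.

Finally, $Nq^k\to0$. So Lemma~\ref{lem:cost} with $\kappa=k-2$ and Lemma~\ref{lem:det}\ref{db} give $\mu(c_0q)\to0$. The theorem follows with $c(n)=\hat p/q$.
\end{proof}

\subsection{Homothetic copies and polynomial progressions}
We treat both settings together, with $s=1$ in Theorem~\ref{thm:gallai} and $d=1$ in Theorem~\ref{thm:poly}. Thus $N=n^d$, and we put $q=n^{-1/(s(k-1))}$. We may assume that $0\in S$ and that $P_1=0$, respectively. Every edge has parameter $h=O(n^{1/s})$, and two vertices with prescribed roles in an edge leave at most $s$ values of~$h$. So $\Delta_1=O(n^{1/s})$ and $\Delta_2=O(1)$, which gives~\ref{A1}.

For \ref{A2} we use the finitary form of the theorem of Bergelson and Leibman~\cite{BL}, whose linear case is due to Furstenberg and Katznelson~\cite{FK}.

\begin{theorem}[Bergelson \& Leibman]\label{thm:BL}
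Let $\mathbf P_1=0,\mathbf P_2,\dots,\mathbf P_k\in\ZZ[X]^D$ vanish at~$0$, and let $\rho>0$. There is $M$ such that every subset of $[M]^D$ of density at least $\rho$ contains $z+\mathbf P_1(\lambda),\dots,z+\mathbf P_k(\lambda)$ for some $z\in[M]^D$ and $\lambda\in[M]$.
\end{theorem}

The next lemma follows by the averaging argument of Varnavides~\cite{Var}. For polynomials this argument appears in the work of Tao and Ziegler~\cite{TZ}.

\begin{lemma}\label{lem:super}
The hypergraphs in Theorems~\ref{thm:gallai} and~\ref{thm:poly} satisfy \ref{A2}.
\end{lemma}

\begin{proof}
For $S=\{v_1,\dots,v_k\}$ put $D=d$, $\mathbf P_i(\lambda)=\lambda v_i$, and $\Phi_h(z)=hz$. For $P_i=\sum_{j=1}^sa_{ij}X^j$ put $D=s$, $\mathbf P_i(\lambda)=(a_{ij}\lambda^j)_{j\le s}$, and $\Phi_h(z)=\sum_jz_jh^j$. In both cases $\Phi_h$ is linear, and the points $\Phi_h(\mathbf P_i(\lambda))$ form the pattern with parameter~$\lambda h$.

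Let $U\subseteq[n]^d$ have density at least $\beta$, and let $M$ be given by Theorem~\ref{thm:BL} for $\rho=\beta2^{-d-1}$. For $1\le h\le(n/(sM))^{1/s}$, the map $\Phi_h$ sends $[M]^D$ into $[n]^d$. If $x$ is uniform in $\{-n+1,\dots,n\}^d$, then the set $\{z\in[M]^D\colon x+\Phi_h(z)\in U\}$ has expected density at least~$2\rho$. So its density is at least $\rho$ with probability at least~$\rho$.

Thus $\Omega(n^{d+1/s})$ pairs $(x,h)$ yield a pattern in $U$ with base point $x+\Phi_h(z)$ and parameter $\lambda h$. Only $O(n^d)$ of these pairs give a pattern with repeated points, and each edge arises from $O(1)$ pairs. Hence $U$ spans $\Omega(n^{d+1/s})=\Omega(Nq^{1-k})$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gallai}]
We verify \ref{A3} with $t=d$. Every edge has affine hull~$\RR^d$. So we can steer in such a way that $x_j-x_{j-1}$ is linearly independent of the previous differences. Prescribe $x_0$, $x_d$, and the roles of $x_{j-1}$ and $x_j$ in every $e_j$. Then $x_d-x_0$ is a combination of $d$ known independent vectors, whose coefficients are the parameters of the $d$ edges. These parameters are therefore determined. Hence at most $k^{2d}=O(q^{(1-k)d}/N)$ steered walks lead from $x_0$ to~$x_d$, and the first assertion follows from Theorem~\ref{thm:main}.

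Lemma~\ref{lem:cost} applies with $\kappa=d(k-1)-1$. Let $|W|\le k-1+\kappa$, so that $|W|<k^2$ because $d<k$. Fix three points of~$S$. If an edge has at least $k-1$ vertices in $W$, then two of these three points have their images in $W$, and these images determine the edge. So there are at most $3|W|^2<3k^4$ such edges. If $r^{k-1}\ge3k^4$, then Lemma~\ref{lem:det}\ref{da} gives $\mu(c_0q)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We use the mean value estimate of Linnik and Hua (see \cite[Chapter~19]{Hua}). It states that if $Q\in\ZZ[X]$ has degree $s$, and $t$ is a sufficiently large even integer in terms of~$s$, then
\begin{equation}\label{eq:hua}
\int_0^1\Big|\sum_{h=1}^He^{2\pi i\xi Q(h)}\Big|^t\,d\xi=O(H^{t-s})\,.
\end{equation}

Fix one representation of every edge. For each $i$ there is an $i'$ with $\deg(P_{i'}-P_i)=s$. When a walk enters an edge in role $i$, we let it leave in role~$i'$. Once the roles are prescribed, a steered walk of length $t$ from $x$ to $y$ is determined by a solution of
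\[
Q_1(h_1)+\dots+Q_t(h_t)=y-x\qquad\text{with }1\le h_j\le H=O(n^{1/s})\,,
\]
where $Q_1,\dots,Q_t$ are fixed polynomials of degree~$s$. By orthogonality, H\"older's inequality, and~\eqref{eq:hua}, there are $O(H^{t-s})=O(q^{(1-k)t}/N)$ solutions. So \ref{A3} holds, and Theorem~\ref{thm:main} gives the first assertion.

Lemma~\ref{lem:cost} applies with $\kappa=s(k-1)-1$. If $|W|\le k-1+\kappa<k(s+1)$, then, as in the previous proof, at most $3s|W|^2<3k^2(s+1)^3$ edges have at least $k-1$ vertices in~$W$. Lemma~\ref{lem:det}\ref{da} gives the second assertion.
\end{proof}

\subsection{A polynomial pattern with a coarse threshold}\label{sec:example}
Let $r=2$ and $(P_1,P_2,P_3)=(0,Q,2Q)$, where
\[
Q(X)=X+X(X-1)(X-2)(X-3)(X-4)\,.
\]
Then $Q(h)=h$ for $1\le h\le4$. Every $2$-colouring of nine consecutive integers contains a monochromatic three-term progression, whose difference is at most~$4$. So nine consecutive integers are not colourable, and $\hat p=O(n^{-1/9})$.

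At $p=\hat p$, each edge of a growth sequence contributes a factor $O(\Delta_1p^2+p)=O(n^{-1/45})$ to the expected number of such sequences. Hence a.a.s.\ there is no growth sequence with $45$ edges, and all components of the hypergraph induced on $V_p$ have bounded size. The threshold is therefore local, and thus coarse.

\section{Concluding remarks}\label{sec:remarks}

\subsection{Small patterns and few colours}
For the finitely many pairs $(k,r)$ with $r^{k-1}<3k^4$, Theorem~\ref{thm:gallai} reduces sharpness to the absence of bounded non-colourable subsets, but we have not decided whether such subsets appear. The first case is that of corners $\{(x,y),(x+h,y),(x,y+h)\}$ and two colours, where we expect a sharp threshold. For polynomials both alternatives occur, and it would be interesting to classify the patterns with a local threshold.

\subsection{Configurations without a density theorem}
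Condition \ref{A2} enters the proof of Theorem~\ref{thm:main} through Facts~\ref{fact:one} and~\ref{fact:janson}, while Lemmas~\ref{lem:spread} and~\ref{lem:cores} need from it only that $\cH$ has $\Omega(Nq^{1-k})$ edges. For a Ramsey theorem without a density version, these lemmas still give few cores, each pinning a positive proportion of the vertices. What is missing is a reason why the pinned vertices should obstruct a colouring. In the symmetric setting this is supplied by the star-constellation property of~\cite{FKSS}.

\subsection{The constant and the window}
Our proof does not show that $c(n)$ in Theorem~\ref{thm:primes} converges, and it gives no explicit bound on the width of the critical window.

\end{document}
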